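\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ii}{{\rm i}}
\newcommand{\wO}{\widetilde O}
\newcommand{\boE}{{\mathcal E}}
\newcommand{\boH}{{\mathcal H}}
\newcommand{\boP}{{\mathcal P}}
\newcommand{\boW}{{\mathcal W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\cqfd{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{A minimal lamination of $\R^3$ with a non-proper leaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
A minimal lamination of $\R^3$ is a closed set which is a disjoint union of connected, complete, injectively immersed minimal surfaces, called leaves, and which is locally (in Lipschitz charts) the product of a disk with a closed subset of an interval. There are two obvious kinds of examples: a connected, properly embedded minimal surface, and a closed set of parallel planes.

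\medskip

Meeks and Rosenberg \cite{MR} studied these laminations in their proof of the uniqueness of the helicoid. They showed that a non-proper leaf is properly embedded in an open half-space or slab, whose boundary planes are leaves. Whether such a leaf exists was left open. An equivalent question is whether a complete embedded minimal surface must be proper if its curvature is bounded in each ball of $\R^3$. We prove that the obvious laminations are not the only ones.

\begin{theorem}
\label{main}
There exists a connected, complete, embedded minimal surface $M$ in the half-space $x_3<0$ whose closure is a minimal lamination of $\R^3$ with exactly two leaves, $M$ and the plane $x_3=0$. It has infinite genus and infinitely many catenoidal ends. Its Gauss curvature satisfies
$$|K(x)|\leq C\,\big(\log(2+|x|)\big)^{15}\qquad\mbox{for all $x\in M$.}$$
\end{theorem}

Adding the mirror image of $M$ gives a lamination with two disjoint non-flat leaves. So the half-space theorems of Hoffman and Meeks \cite{HM} do not extend to laminations.

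\medskip

The method comes from Traizet's paper \cite{horo}. We open a node at each catenoidal neck and attach a constant of integration to each component. The period problem is then written as one set of equations per neck, so the topology of the surface never enters. We work with spinors, which makes conformality automatic. Since there are infinitely many necks, of many different sizes, we use a fixed point theorem in place of the implicit function theorem.

\medskip

Here is a heuristic picture. Consider horizontal coaxial circles of radii $R_j\to\infty$. At the $j$-th circle, $3^{j-1}$ sheets arrive from inside with logarithmic slope $2^{1-j}$, and $3^j$ flat disks are attached. On the outside, $3^{j-1}$ sheets go down to infinity with slope $-2^{-j}$, and $3^j$ sheets go up to the next circle with slope $2^{-j}$. The sum of the slopes and the sum of their squares are the same on both sides, so the circle is in equilibrium. If $\sum 2^{-j}\log R_j<\infty$, the flat disks converge to a plane. We replace each circle by a tower of rings of small necks. The necks go to infinity with $j$, so the curvature stays locally bounded.

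\medskip

The ends which go down are needed for the equilibrium, and we do not answer the following question.
\begin{question}
Is there a minimal lamination of $\R^3$ with a non-flat leaf contained in a slab?
\end{question}

Section \ref{sec-towers} describes the configuration of necks, and Section \ref{sec-background} recalls the spinor representation. The spinors are constructed in Section \ref{sec-data} and the period problem is solved in Section \ref{sec-period}. In Section \ref{sec-embedded} we prove embeddedness and identify the closure of the surface. The appendix proves that the towers are non-degenerate.

\subsection{Related works}
A complete embedded minimal surface is known to be proper if it has bounded curvature (Rosenberg \cite{rosenberg}), if it has finite topology (Colding and Minicozzi \cite{CM}), or if it has finite genus and is a leaf of a lamination (Meeks, P\'erez and Ros \cite{MPR1}, see also \cite{MPR2}). Theorem \ref{main} shows that the first result fails if the curvature may grow like a power of $\log|x|$, and that the last one fails in infinite genus.

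\medskip

Jorge and Xavier \cite{JX} constructed complete immersed examples in a slab. Non-proper embedded examples were found in ${\mathbb H}^2\times\R$ by Rodr\'{\i}guez and Tinaglia \cite{RT}, and in $\R^{n+1}$, $n\geq 3$, by Aryan and McWeeney \cite{AM}, who ask about the case $n=2$.

\medskip

The closest construction is Traizet's properly embedded surface with infinitely many catenoidal ends and unbounded curvature \cite{unbounded}. The forces between necks are those of \cite{nosym}, and opening infinitely many nodes by a contraction argument follows \cite{crelle}. Our towers resemble Karcher's saddle towers \cite{karcher}, bent along circles as in Kapouleas \cite{kapouleas}, where a fixed point theorem is also used.

\section{Towers of necks}
\label{sec-towers}
\subsection{Notations}
We fix a large integer $\mu$, put $m=9^{2\mu}$, and then fix a large number $L\geq m$. Define
$$n_j=3^j,\qquad N_j=9^{\mu+\max(j,\mu)},\qquad R_j=\exp\big(L(3/2)^j\big),$$
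and $k_0=0$, $k_{j+1}=k_j+n_j$. Note that $m$ divides $N_j$, that $n_j^2/N_j\leq 9^{-\mu}$, and that $R_{j+1}=R_j^{3/2}$.

The letter $C$ and the symbols $O$ and $\asymp$ refer to absolute constants. When an index $j$ is under discussion, $\wO(A)$ denotes a quantity bounded by $C(\log R_j)^CA$. For instance $N_j=\wO(1)$. Taking $L$ large, a quantity $\wO(R_j^{-\alpha})$ with $\alpha>0$ is smaller than any given negative power of $\log R_j$, uniformly in $j$. For a sequence $u$ we write $\Delta u_k=u_{k+1}-u_k$ and $\Delta^2u_k=u_{k+1}-2u_k+u_{k-1}$.

\medskip

The surface has sheets indexed by $k\geq 0$. A neck at {\em level} $k$ joins the sheets $k$ and $k+1$. Each neck $i$ has a position $p_i\in\C$ and a size $c_i>0$.
\begin{itemize}
\item Tower $0$ is a single neck at level $0$, with $p_i=0$ and $c_i=1$.
\item For $j\geq1$, tower $j$ has a ring of $N_j$ necks at each level $k$ such that $k_{j-1}<k<k_{j+1}$.
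\end{itemize}
Sheet $k$ has {\em generation} $j$ if $k_j<k\leq k_{j+1}$, and sheet $0$ has generation $0$. A sheet of generation $j$ meets only the towers $j$ and $j+1$.

\subsection{The parameters}
There are five groups of parameters.

\medskip

(1) Numbers $q_j\in[1.49,1.51]$ for $j\geq1$. Put $F_0=1$ and $F_j=q_jF_{j-1}$. Let $\Phi_k$ be affine on each interval $[k_j,k_{j+1}]$, with $\Phi_{k_j}=F_j$, and let $\Phi_{-1}=0$. The successive slopes $1$ and $F_j(q_{j+1}-1)/n_j$, $j\geq 0$, are positive and decreasing. Hence
\begin{equation}
\label{concave}
\Delta^2\Phi_k\leq0\qquad\mbox{for $k\geq0$.}
\end{equation}

(2) Numbers $a_k$ with $|a_k|\leq3^{-\mu}$, for $k_j<k<k_{j+1}$. They determine the total size $\varphi^j_k$ of the necks of tower $j$ at level $k$. We put $\varphi^j_{k_j}=F_j$, $\varphi^j_k=0$ if $k$ is not a level of tower $j$, and
$$\Delta^2\varphi^j_k=\frac{a_kF_j}{n_j^2},\qquad \varphi^j_k+\varphi^{j+1}_k=\Phi_k\qquad\mbox{for $k_j<k<k_{j+1}$.}$$
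For $j\geq1$, the graph of $\varphi^j$ is close to a tent with its peak at $k_j$:
\begin{equation}
\label{tent}
\Delta\varphi^j_k=(1+O(3^{-\mu}))\times\begin{cases}F_j/n_{j-1}&\mbox{if $k_{j-1}\leq k<k_j$,}\\ -F_j/n_j&\mbox{if $k_j\leq k<k_{j+1}$.}\end{cases}
\end{equation}
If $k$ is a level of tower $j$ and $d_k$ is its distance to $\{k_{j-1},k_{j+1}\}$, then
\begin{equation}
\label{tent2}
\varphi^j_k\asymp \frac{F_jd_k}{n_j},\qquad\mbox{and}\qquad
|\Delta^2\varphi^j_k|+|\Delta^2\varphi^{j-1}_k|\leq C3^{-\mu}\frac{F_j}{n_j^2}\quad\mbox{if $k\neq k_j$.}
\end{equation}

(3) Numbers $y^j_k$ with $|y^j_k|\leq1/n_j$, for each pair of consecutive levels $k,k+1$ of tower $j$. Define $Y^j_k$ by $Y^j_{k_j}=0$ and $\Delta Y^j_k=y^j_k$. Then $|Y^j_k|\leq1$.

\medskip

(4) For $j\geq1$, a vector $w^j=(\gamma_i,\eta_i,\chi_i)$ of real numbers indexed by the necks of tower $j$, with entries bounded by $R_j^{-1/4}$. The necks of the ring at level $k$ are labelled by $X_i\in(\Z+\frac k2)/N_j\Z$, and we define
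$$c_i=\frac{\varphi^j_k}{N_j}+\gamma_i,\qquad
p_i=R_j\exp\Big(\frac{2\pi}{N_j}\big(Y^j_k+\eta_i+\ii(X_i+\chi_i)\big)\Big).$$
We require $w^j$ to belong to the space $\boW_j$ defined by two conditions. Each of $\gamma,\eta,\chi$ has zero sum on each ring. The configuration is invariant under the dihedral group generated by $z\mapsto e^{2\pi\ii/m}z$ and $z\mapsto\bar z$. (So $\gamma,\eta,\chi$ have period $N_j/m$ in $X$, with $\gamma,\eta$ even and $\chi$ odd.)

\medskip

(5) For each neck of tower $j\geq0$, two complex numbers $\sigma_i,\beta_i$ bounded by $R_j^{-1/2}$. We require $\sigma_i$ to be invariant under the rotations, $\beta_i$ to rotate like $p_i$, and both to be conjugated by the reflection.

\medskip

The set $\boP$ of all parameters is a product of finite dimensional compact convex sets. On $\boP$, the sizes in tower $j$ satisfy $c_i^{\pm1}=\wO(1)$. Two necks of tower $j$ which meet the same sheet are at distance at least $R_j/N_j$.

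\subsection{The energy of a tower}
For distinct necks, let $\omega_{ii'}$ be $2$ if their levels are equal, $-1$ if their levels are consecutive, and $0$ otherwise. For $j\geq1$, define
$$\boE_j=\sum_{i<i'}\omega_{ii'}c_ic_{i'}\log|p_i-p_{i'}|-\sum_ic_i^2\Big(\log\frac2{c_i}+\frac12\Big)-\sum_ic_i\,\Delta^2\varphi^{j-1}_{k(i)}\log|p_i|.$$
The sums run over the necks of tower $j$, and $k(i)$ is the level of $i$. We regard $\boE_j$ as a function of an unconstrained vector $w^j$, the other parameters being fixed.

\begin{lemma}
\label{gradient}
Let
$$T_k=\varphi^j_k\varphi^j_{k+1}\tanh(\pi y^j_k),\qquad
S_k=\varphi^j_k\Big(\Delta^2\varphi^j_k+2\Delta^2\varphi^{j-1}_k+\frac{2\varphi^j_k}{N_j}\Big),$$
with $T_{k_{j-1}}=T_{k_{j+1}-1}=0$. At $w^j=0$, the gradient of $\boE_j$ is constant on each ring, and at level $k$,
\begin{align*}
\frac{N_j^2}{\pi}\frac{\partial\boE_j}{\partial\eta_i}&=T_k-T_{k-1}-S_k,\\
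\frac{\partial\boE_j}{\partial\gamma_i}&=-(\Delta^2\varphi^{j-1}_k+\Delta^2\varphi^j_k)\log R_j+O\Big(\frac{F_j\log R_j}{N_j}\Big).
\end{align*}
\end{lemma}
Proof: Write $N=N_j$, and let $r$ be the radius of the ring of $i$. On that ring,
$$\prod_{i'\neq i}|p_i-p_{i'}|=Nr^{N-1},\qquad \sum_{i'\neq i}\frac{p_i}{p_i-p_{i'}}=\frac{N-1}2.$$
On an adjacent ring, of radius $r'=re^{2\pi y/N}$, the product is $r^N+r'^N$ and the sum is $\frac N2(1-\tanh\pi y)$. The first formula follows from the sums. The second one follows from the products, because $\log r=\log R_j+O(1/N)$ and $|\log c_i|+\log N=O(\log R_j)$.
\cqfd

Let $\boH_j$ be the Hessian of $\boE_j$ at $w^j=0$. It commutes with the rotation of angle $2\pi/N_j$ and with the reflection, so it preserves $\boW_j$. The following is proved in Appendix \ref{appendix}.
\begin{proposition}
\label{hessian}
For $\mu$ and $L$ large, $\boH_j$ is invertible on $\boW_j$ and $\|\boH_j^{-1}\|=\wO(1)$, uniformly on $\boP$.
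\end{proposition}

\section{Background material}
\label{sec-background}
\subsection{Spinor representation}
We identify $\R^3$ with $\C\times\R$. Let $s=(f,g)$ be a nowhere vanishing holomorphic map from a domain of $\C$ to $\C^2$. Then
\begin{equation}
\label{weier}
dW=f^2dz-\overline{g^2dz},\qquad dh=2\Re(fg\,dz)
\end{equation}
defines locally a conformal minimal immersion $(W,h)$, see \cite{KS}. Its metric is $|s|^4|dz|^2$ and its curvature is
\begin{equation}
\label{curvature}
K=-4|fg'-gf'|^2/|s|^8.
\end{equation}
The pair $s=(1,e/z)$ with $e$ real gives the catenoid $(z+e^2/\bar z,\,2e\log|z|)$, whose waist has radius $2|e|$.

\subsection{Opening nodes}
Take a copy of $\C$ for each sheet. A neck $i$ at level $k$ has a lower node $\nu$ in sheet $k$ and an upper node $\nu^*$ in sheet $k+1$, and we put $\nu^{**}=\nu$. Define
$$z_\nu=p_i,\qquad z_{\nu^*}=p_i+\beta_i,\qquad e_\nu=-\frac{c_i}2-\sigma_i,\qquad e_{\nu^*}=-\overline{e_\nu}.$$
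For any node $\nu$, lower or upper, let $\zeta_\nu=z-z_\nu$. Let $\Sigma_k$ be sheet $k$ minus the disks $|\zeta_\nu|\leq|e_\nu|/2$. We identify a point $z$ of the annulus $|e_\nu|/2<|\zeta_\nu|<2|e_\nu|$ with the point $z^*$ near $\nu^*$ such that
$$(z-z_\nu)\,\overline{(z^*-z_{\nu^*})}=e_\nu^2.$$
This gives a connected surface $\Sigma$. It is a Riemann surface if we reverse the complex structure of the odd sheets. The {\em waist} of the neck is the circle $|\zeta_\nu|=|e_\nu|$.

Let $J(f,g)=(-\bar g,\bar f)$. We want the spinors to satisfy, in each annulus,
\begin{equation}
\label{glue}
s(z)=\frac{e_\nu}{\zeta_\nu}\,Js(z^*).
\end{equation}
Since $J^2=-1$, the relations at $\nu$ and $\nu^*$ are equivalent. Since $d\overline{z^*}=-e_\nu^2\zeta_\nu^{-2}dz$, they imply
\begin{equation}
\label{forms}
f^2dz=-\overline{(g^2dz)^*},\qquad g^2dz=-\overline{(f^2dz)^*},\qquad fg\,dz=\overline{(fg\,dz)^*},
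\end{equation}
where the star means evaluation on the other sheet. So the forms \eqref{weier} are globally defined on $\Sigma$.

\section{The spinor data}
\label{sec-data}
\subsection{Existence}
In the sums below, $\nu'$ runs over the nodes other than $\nu$ which lie in the same sheet as $\nu$. Put
$$\alpha_\nu=\sum_{\nu'}\frac{e_{\nu'}}{z_\nu-z_{\nu'}}.$$
If $\nu$ belongs to tower $j$, then $|z_\nu-z_{\nu'}|^{-1}=\wO(R_j^{-1})$ for all $\nu'$. In particular $\alpha_\nu=\wO(R_j^{-1})$.

\begin{proposition}
\label{spinors}
There exist holomorphic maps $s=(f,g):\Sigma_k\to\C^2$, equal to $(1,0)$ at infinity, which satisfy \eqref{glue}. They depend continuously on the parameters and respect the dihedral symmetry. On each sheet
\begin{equation}
\label{polar}
s=(1,0)+\sum_\nu P_\nu,\qquad P_\nu=\frac{e_\nu}{\zeta_\nu}\big((0,1)+\wO(R_{j(\nu)}^{-1})\big),
\end{equation}
where $j(\nu)$ is the tower of $\nu$. In the annulus around a node $\nu$ of tower $j$,
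\begin{equation}
\label{local}
f=1-\frac{e_\nu\overline{\alpha_{\nu^*}}}{\zeta_\nu}+\wO(R_j^{-5/3}),\qquad
g=\alpha_\nu+\frac{e_\nu}{\zeta_\nu}+\wO(R_j^{-5/3}).
\end{equation}
\end{proposition}
Proof: The unknowns are bounded holomorphic maps $s_\nu$ on the disks $|\zeta_\nu|<2|e_\nu|$, with the supremum norm over all $\nu$. Define
$$P_\nu(z)=\frac{e_\nu}{\zeta_\nu}Js_{\nu^*}(z^*).$$
This is holomorphic for $|\zeta_\nu|>|e_\nu|/2$ and vanishes at infinity. Consider the equations
$$s_\nu=(1,0)+\sum_{\nu'}P_{\nu'}.$$
At a node of tower $j$, the linear part of the right-hand side has norm $\wO(R_j^{-1})\leq\frac12$. So there is a unique bounded solution, and $s_\nu=(1,0)+\wO(R_j^{-1})$. This gives \eqref{polar}.

Near $\nu$ we have $s=s_\nu+P_\nu$. The transformation \eqref{glue} sends $s_{\nu^*}$ to $P_\nu$ and $P_{\nu^*}$ to $s_\nu$, so \eqref{glue} holds. Inserting \eqref{polar} in the equation for $s_\nu$ gives
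$$s_\nu=(1,\alpha_\nu)+\wO(R_j^{-1}R_{j-1}^{-1}),$$
and \eqref{local} follows.

Rescale all disks to the unit disk. The Neumann series converges uniformly, and at a given node each of its terms depends continuously on finitely many parameters. This proves continuity for the product topology. Uniqueness gives $s(\bar z)=\overline{s(z)}$, and $f(\theta z)=f(z)$, $g(\theta z)=\theta^{-1}g(z)$ for $\theta^m=1$.
\cqfd

By \eqref{polar}, $f$ is close to $1$ and $s$ is uniformly bounded on each $\Sigma_k$. In particular $s$ does not vanish.

\subsection{Primitives}
Let $u$ be one of the functions $f^2$, $g^2$, $fg$ on $\Sigma_k$. Let $\rho_\nu(u)$ be the coefficient of $\zeta_\nu^{-1}$ in its Laurent series around $\nu$. By \eqref{local}, up to errors $\wO(R_j^{-5/3})$,
\begin{equation}
\label{residues}
\rho_\nu(f^2)=-2e_\nu\overline{\alpha_{\nu^*}},\qquad\rho_\nu(g^2)=2e_\nu\alpha_\nu,\qquad\rho_\nu(fg)=e_\nu.
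\end{equation}
Let $I(u)$ be the primitive of $u-\sum\rho_\nu(u)/\zeta_\nu$ which has no constant term at infinity. Define single-valued functions on $\Sigma_k$ by
\begin{align*}
W_k&=I(f^2)-\overline{I(g^2)}+2\sum_\nu\rho_\nu(f^2)\log|\zeta_\nu|,\\
h_k&=2\Re I(fg)+2\sum_\nu\Re\rho_\nu(fg)\log|\zeta_\nu|.
\end{align*}
Each of $f^2-1$, $g^2$, $fg$ is the sum of its polar parts at the nodes. In the annulus around $\nu$, these functions equal $0$, $e_\nu^2/\zeta_\nu^2$, $e_\nu/\zeta_\nu$ respectively, up to $\wO(R_{j(\nu)}^{-1})$. We estimate the Laurent coefficients by Cauchy's formula and integrate. On a sheet of generation $j$, in the region where $|\zeta_\nu|\geq|e_\nu|$ for all $\nu$, this gives
\begin{align}
\label{W}
W_k&=z+\sum_\nu\overline{e_\nu^2/\zeta_\nu}+\wO(R_j^{-1})\log(2+|z|),\\
\label{h}
h_k&=2\sum_\nu\Re\rho_\nu(fg)\log|\zeta_\nu|+\wO(R_j^{-1}).
\end{align}

\section{The period problem}
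\label{sec-period}
\subsection{Formulation of the problem}
For a neck $i$ at level $k$, with lower node $\nu$, define
$$A_i=\rho_\nu(fg)+\frac{c_i}2,\qquad \Pi_i=\rho_\nu(f^2)+\overline{\rho_\nu(g^2)}.$$
Let $B_i$ and $V_i$ be the mean values on the waist of $W_{k+1}(z^*)-W_k(z)$ and $h_{k+1}(z^*)-h_k(z)$.

\begin{proposition}
\label{formulation}
Assume that $A_i=\Pi_i=B_i=0$ for all necks, and that $V_i$ only depends on the level of $i$. Define constants $t_k$ by $t_0=0$ and $t_{k+1}=t_k-V_i$, where $i$ is at level $k$. Then the maps $(W_k,h_k+t_k)$ define a minimal immersion of $\Sigma$.
\end{proposition}
Proof: By \eqref{forms}, the conditions $\Im\rho_\nu(fg)=0$ and $\rho_\nu(f^2)+\overline{\rho_\nu(g^2)}=0$ pass from the lower node to the upper node. So they hold at all nodes, and $W_k,h_k$ satisfy \eqref{weier}. In each annulus, the maps coming from the two sheets have the same differential and the same mean value on the waist. Hence they agree.
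\cqfd

\subsection{Main result}
\begin{proposition}
\label{solution}
For $\mu$ and $L$ large, some point of $\boP$ satisfies the hypothesis of Proposition \ref{formulation}.
\end{proposition}
For the neck of tower $0$, $\Pi_i=B_i=0$ by rotational symmetry. For a neck of tower $j\geq1$, we replace $\Pi_i$ by $Z_i=4\pi\overline{p_i}\,\Pi_i/N_j$.

\subsection{Expansion of the periods}
\begin{proposition}
\label{expansion}
For a neck $i$ of tower $j$ at level $k$,
\begin{equation}
\label{AB}
A_i=-\sigma_i+\wO(R_j^{-5/3}),\qquad B_i=\beta_i+\wO(R_j^{-2/3}),
\end{equation}
\begin{equation}
\label{V}
V_i=\sum_{i'\neq i}\omega_{ii'}c_{i'}\log|p_i-p_{i'}|-2c_i\log\frac2{c_i}+\wO(R_j^{-1/3}).
\end{equation}
If $j\geq1$, then up to errors $\wO(R_j^{-1/3})$,
\begin{equation}
\label{VZ}
V_i=\frac{\partial\boE_j}{\partial\gamma_i}+v^j_k,\qquad
Z_i=\frac{\partial\boE_j}{\partial\eta_i}+\ii\frac{\partial\boE_j}{\partial\chi_i},
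\end{equation}
where $v^j_k=-\Delta^2\varphi^{j+1}_k\log R_{j+1}+O(F_j/N_j)$ is constant on the ring.
\end{proposition}
Proof: The estimate of $A_i$ is \eqref{residues}. The two sheets which meet the neck have generation $j-1$ or $j$, and $R_{j-1}^{-1}=R_j^{-2/3}$. By \eqref{W}, on the waist, $W_k-z_\nu$ and $W_{k+1}-z_{\nu^*}$ are both equal to $(z-z_\nu)+(z^*-z_{\nu^*})$ up to $\wO(R_j^{-2/3})$. This gives $B_i$.

All the parameters $\sigma,\beta$ on these two sheets are bounded by $R_{j-1}^{-1/2}=R_j^{-1/3}$. So \eqref{V} follows from \eqref{h} and \eqref{residues}. In the same way,
$$\Pi_i=c_i\,\overline{(\alpha_{\nu^*}-\alpha_\nu)}+\wO(R_j^{-4/3})
=\frac{c_i}2\sum_{i'\neq i}\frac{\omega_{ii'}c_{i'}}{\overline{p_i}-\overline{p_{i'}}}+\wO(R_j^{-4/3}).$$

Only the towers $j-1$, $j$, $j+1$ contribute to these sums. For $i'$ in tower $j-1$ we have $p_{i'}/p_i=O(R_j^{-1/3})$, so we may replace $p_{i'}$ by $0$. The coefficients $\omega_{ii'}c_{i'}$ of that tower add up to $-\Delta^2\varphi^{j-1}_k$, which produces the last term of $\boE_j$. For $i'$ in tower $j+1$ we have $p_i/p_{i'}=O(R_j^{-1/2})$. Up to the allowed error, that tower contributes nothing to $Z_i$, and it contributes $v^j_k=\sum\omega_{ii'}c_{i'}\log|p_{i'}|$ to $V_i$.
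\cqfd

Let $\langle\cdot\rangle^j_k$ denote the mean over the ring of tower $j$ at level $k$. By symmetry $\langle\Im Z\rangle^j_k=0$. Let $\Theta^j\in\boW_j$ be the vector obtained from $(V_i,\Re Z_i,\Im Z_i)$ by subtracting the means.

The third derivatives of $\boE_j$ are $\wO(1)$, so
$$\nabla\boE_j(w^j)=\nabla\boE_j(0)+\boH_jw^j+\wO(R_j^{-1/2}).$$
The first term is constant on each ring and the second has zero means. Lemma \ref{gradient} and \eqref{VZ} therefore give
\begin{align}
\label{E1}
\Theta^j&=\boH_jw^j+\wO(R_j^{-1/3}),\\
\label{E2}
\frac{N_j^2}\pi\langle\Re Z\rangle^j_k&=T_k-T_{k-1}-S_k+\wO(R_j^{-1/3}),\\
\label{E3}
\langle V\rangle^j_k&=-(\Delta^2\varphi^{j-1}_k+\Delta^2\varphi^j_k)\log R_j\\
&\qquad-\Delta^2\varphi^{j+1}_k\log R_{j+1}+O\Big(\frac{F_j\log R_j}{N_j}\Big).\nonumber
\end{align}

\subsection{Solution of the period problem}
We define a continuous map from $\boP$ to itself. The new value of each parameter is marked with a tilde.

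\medskip

{\em The parameters $\sigma$, $\beta$, $w$.} Put
$$\tilde\sigma_i=\sigma_i+A_i,\qquad\tilde\beta_i=\beta_i-B_i,\qquad\tilde w^j=w^j-\boH_j^{-1}\Theta^j.$$
These have the required symmetries. By \eqref{AB}, \eqref{E1} and Proposition \ref{hessian}, $\tilde\sigma_i,\tilde\beta_i=\wO(R_j^{-2/3})$ and $\tilde w^j=\wO(R_j^{-1/3})$. So they satisfy the required bounds when $L$ is large.

\medskip

{\em The parameters $a$.} A level $k$ with $k_j<k<k_{j+1}$ has two rings, and $\Delta^2\varphi^{j-1}_k=\Delta^2\varphi^{j+2}_k=0$. By \eqref{E3},
$$\langle V\rangle^j_k-\langle V\rangle^{j+1}_k=\frac{F_j\log R_j}{2n_j^2}\big(a_k+O(9^{-\mu})\big).$$
Put
$$\tilde a_k=a_k-\frac{2n_j^2}{F_j\log R_j}\big(\langle V\rangle^j_k-\langle V\rangle^{j+1}_k\big).$$
Then $\tilde a_k=O(9^{-\mu})$, so $|\tilde a_k|\leq3^{-\mu}$ when $\mu$ is large.

\medskip

{\em The parameters $y$.} For each level $k$ of tower $j$, let
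$$\widehat S_k=T_k-T_{k-1}-\frac{N_j^2}\pi\langle\Re Z\rangle^j_k.$$
By \eqref{E2}, $\widehat S_k=S_k+\wO(R_j^{-1/3})$. By \eqref{tent2},
\begin{equation}
\label{offpeak}
|\widehat S_k|\leq C3^{-\mu}F_j^2d_k/n_j^3\qquad\mbox{for $k\neq k_j$.}
\end{equation}
Define $\tilde y^j_k$ by
$$\varphi^j_k\varphi^j_{k+1}\tanh(\pi\tilde y^j_k)=\begin{cases}\sum_{l\leq k}\widehat S_l&\mbox{if $k<k_j$,}\\ -\sum_{l>k}\widehat S_l&\mbox{if $k\geq k_j$,}\end{cases}$$
where $l$ runs over levels of tower $j$. The peak does not occur in these sums, so they are $O(3^{-\mu}F_j^2d_k^2/n_j^3)$. Also $\varphi^j_k\varphi^j_{k+1}\asymp F_j^2d_k^2/n_j^2$. Hence $\tilde y^j_k$ is well defined and $|\tilde y^j_k|\leq C3^{-\mu}/n_j\leq1/n_j$.

\medskip

{\em The parameters $q$.} At the peak, \eqref{tent} gives
$$S_{k_j}=\frac{F_jF_{j-1}}{n_{j-1}}\Big(2-\frac43q_j+O(3^{-\mu})\Big).$$
Put
$$\tilde q_j=q_j+\frac{3n_{j-1}}{4F_jF_{j-1}}\sum_l\widehat S_l.$$
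Using \eqref{offpeak}, $\tilde q_j=\frac32+O(3^{-\mu})$, which belongs to $[1.49,1.51]$.

\medskip

The set $\boP$ is a compact convex subset of a product of lines. By the Schauder--Tychonoff theorem, our map has a fixed point.

At this point $A_i=B_i=0$ and $\Theta^j=0$, and the means of $V$ agree on any two rings at the same level. The equations $\tilde y=y$ give $T_k-T_{k-1}=\widehat S_k$ for $k\neq k_j$. The equation $\tilde q_j=q_j$ then gives the same identity for $k=k_j$. Hence $\langle\Re Z\rangle^j_k=0$ on all rings. So $Z_i=0$, and $V_i$ only depends on the level. Proposition \ref{solution} is proved.
\cqfd

\section{Embeddedness}
\label{sec-embedded}
Let $M$ be the minimal surface given by Propositions \ref{formulation} and \ref{solution}. Let $M_k$ be the image of the part of sheet $k$ where $|\zeta_\nu|\geq|e_\nu|$ for all $\nu$, so that $M=\bigcup M_k$. By \eqref{W}, each $M_k$ is properly immersed. Its end is catenoidal, with logarithmic growth $\Phi_{k-1}-\Phi_k<0$. The genus of $\Sigma$ is infinite, since each level $k\geq 1$ has at least two necks.

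In this section $x\in\C$ is the horizontal coordinate in $\R^3$. A quantity attached to generation $j$ is called {\em negligible} if it is $O(R_j^{-\alpha})$ for some absolute $\alpha>0$. For $L$ large, it is then much smaller than the size of any neck of the towers $j-2,\dots,j+2$. Let $D_i$ be the disk $|x-p_i|<2c_i$.

\subsection{Geometry of the necks and of the sheets}
By \eqref{polar} and \eqref{W}, the annulus $|e_\nu|/4\leq|\zeta_\nu|\leq4|e_\nu|$ of a neck, described in the two charts and rescaled by $1/c_i$, is $C^1$-close to a compact piece of a vertical catenoid. So it is embedded.

In the region of sheet $k$ where $|\zeta_\nu|\geq2|e_\nu|$ for all $\nu$, the Jacobian $|f|^4-|g|^4$ of $W_k$ is positive. Also $W_k\sim z$ at infinity, and the boundary circles are mapped to curves which are $C^1$-close to the disjoint circles $|x-p_i|=\frac54c_i$. By a degree count, $W_k$ is a diffeomorphism onto the exterior of these curves.

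It follows that $M_k$ is embedded, and is a graph outside the disks $D_i$ of the levels $k-1$ and $k$. Moreover $M_k\cup M_{k+1}$ is embedded above each disk $D_i$ of level $k$.

\medskip

To compare different sheets, define
$$\lambda_i(x)=\log\frac{c_i}2+\operatorname{arccosh}\max\Big(1,\frac{|x-p_i|}{c_i}\Big),$$
$$U_k=t_k+\sum_{k(i)=k-1}c_i\lambda_i-\sum_{k(i)=k}c_i\lambda_i.$$
\begin{lemma}
\label{graph}
On $M_k$, the function $x_3-U_k(x)$ is uniformly negligible.
\end{lemma}
Proof: Since $A_i=0$, \eqref{forms} and \eqref{h} give $x_3=t_k+\sum\pm c_i\log|\zeta_\nu|$ up to a negligible error, with the same signs as in $U_k$. For the node closest to $z$, we use \eqref{W} and the identity
$$\lambda_i\big(p_i+\zeta+c_i^2/(4\bar\zeta)\big)=\log|\zeta|\qquad\mbox{for $|\zeta|\geq c_i/2$.}$$
The error in \eqref{W} has a negligible effect, because $\lambda_i$ is $\frac12$-H\"older with constant $\wO(1)$ and has gradient $O(|x-p_i|^{-1})$ outside $D_i$. For any other node, $|\zeta_\nu|^{-1}=\wO(R_j^{-1})$, where $j$ is the generation of the sheet. So $\log|\zeta_\nu|-\lambda_i(W_k(z))$ is negligible.
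\cqfd

\subsection{The sheets are ordered}
\begin{lemma}
\label{gap}
Let $c^*_k$ be the smallest size at level $k$. Then $U_{k+1}-U_k\geq c^*_k/2$ outside the disks $D_i$ of level $k$. Inside these disks, the negative part of $U_{k+1}-U_k$ is negligible.
\end{lemma}
Proof: For a neck $i$ at level $k$ in tower $j$, let $D'_i$ be the disk $|x-p_i|<R_j^{1/10}$. By \eqref{V} and the definition of $t_k$, in $\overline{D'_i}$ we have
$$U_{k+1}-U_k=2c_i\operatorname{arccosh}\max\Big(1,\frac{|x-p_i|}{c_i}\Big)$$
up to a negligible error. This proves the lemma in these disks.

Let $\Omega$ be the complement of their union. In the expression of $U_{k+1}-U_k$, replace every $\lambda_i$ by the subharmonic function $\log\max(|x-p_i|,c_i/2)$, which is not smaller. Call the result $b$. The necks of the levels $k\pm1$ have negative coefficients, so $b$ is superharmonic in $\Omega$. For the necks of level $k$, the replacement is negligible in $\Omega$. Hence $U_{k+1}-U_k\geq b$ in $\Omega$ up to a negligible error, and $b\geq c^*_k$ on $\partial\Omega$.

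At infinity, $b=-\Delta^2\Phi_k\log|x|+O(1)$, so $b$ is bounded from below by \eqref{concave}. By the minimum principle in an exterior domain of the plane, $b\geq c_k^*$ in $\Omega$.
\cqfd

By Lemmas \ref{graph} and \ref{gap}, $M_{k+1}$ lies strictly above $M_k$ outside the disks of level $k$. We already know that $M_k\cup M_{k+1}$ is embedded above these disks.

The disks of two consecutive levels are disjoint, so $U_{k+2}-U_k\geq\frac14\min(c^*_k,c^*_{k+1})$ everywhere. Add these inequalities, using Lemma \ref{gap} once more if $l-k$ is odd. We get $U_l-U_k\geq\frac18\min(c^*_k,c^*_{k+1})$ for all $l\geq k+2$. So $M_l$ lies strictly above $M_k$ on every vertical line which meets both. Therefore $M$ is embedded.

\subsection{The limit plane}
Let $j\geq2$ and $k_j\leq k<k_{j+1}$. By the definition of $t_k$,
$$U_{k+1}(0)-U_k(0)=-\langle V\rangle^j_k-\sum_{l=j-1}^{j+1}\Delta^2\varphi^l_k\log R_l+O\Big(\frac{F_j}{N_j}\Big).$$
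By \eqref{E3}, this equals
$$\Delta^2\varphi^{j-1}_k\log\frac{R_j}{R_{j-1}}+O\Big(\frac{F_j\log R_j}{N_j}\Big).$$
The first term vanishes unless $k=k_j$, and in that case $\Delta^2\varphi^{j-1}_k=O(F_j/n_j)$. Since $n_j/N_j\leq1/n_j$,
$$\sum_{k_j\leq k<k_{j+1}}|U_{k+1}(0)-U_k(0)|\leq C\frac{F_j\log R_j}{n_j}\leq CL\Big(\frac{1.51\times1.5}3\Big)^j.$$
This is summable. So $U_k(0)$ has a finite limit, which we may assume is $0$ by a vertical translation.

\medskip

Fix a disk $D$ in the horizontal plane. A sheet of generation $j\geq1$ has no node in $|z|<R_j/2$. So for $k$ large, the part of $M_k$ above $D$ is the graph of a function $u_k$, and $\nabla u_k\to0$ by \eqref{polar}. The sequence $u_k$ is increasing and tends to $0$, and the convergence is smooth because the graphs are minimal. Every point of $M$ lies below all these graphs of large index, for a suitable $D$. So $M$ is contained in $x_3<0$.

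Above $\overline D$, the finitely many other pieces $M_k$ form a compact subset of $x_3<0$. Hence $M$ is properly embedded in the open half-space, and $\overline M=M\cup\{x_3=0\}$.

The positive functions $u_{k+1}-u_k$ solve uniformly elliptic linear equations. So on a smaller disk their oscillation ratio is bounded and $|\nabla(u_{k+1}-u_k)|\leq C(u_{k+1}-u_k)$, by the Harnack inequality. Linear interpolation between consecutive graphs then gives a bi-Lipschitz product chart near each point of the plane.

A path of finite length in $M$ stays above some disk $D$. There, the graphs $u_k$ of large index are whole components of $M\cap(D\times\R)$. So the path meets finitely many pieces $M_k$ and stays in a compact subset of $M$. Hence $M$ is complete, and $\overline M$ is a minimal lamination with two leaves.

\subsection{The curvature}
Consider a sheet of generation $j$. The sizes of its necks are at least $C^{-1}F_j/(n_jN_j)\geq C^{-1}m^{-1}19^{-j}$. Since $s$ is bounded on $\Sigma_k$ and $|f|\geq\frac12$, the Cauchy estimates and \eqref{curvature} give
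$$|K|\leq Cm^2\,19^{2j}\leq C(\log R_j)^{15}\qquad\mbox{on $M_k$,}$$
where we used $19^2<(3/2)^{15}$ and $m\leq L$. For $j\geq1$, in the disk $|z|\leq R_j/2$ the Cauchy estimates give $|K|\leq C$. Outside this disk, $|W_k|\geq R_j/4$. The two sheets of generation $0$ have bounded curvature. This gives the curvature estimate and completes the proof of Theorem \ref{main}.
\cqfd

\appendix
\section{Non-degeneracy of the towers}
\label{appendix}
We prove Proposition \ref{hessian}. If $N_j=m$, then $\boW_j=\{0\}$. So we assume $j>\mu$ and drop the index $j$ from $n,N,R,y,\boH$. Let $c_k=\varphi^j_k/N$ and $\iota=F_j/(nN)$. By \eqref{tent} and \eqref{tent2},
$$c_k\asymp\iota d_k,\qquad|\Delta c_k|\leq C\iota,\qquad|\Delta^2c_k|\leq C\iota/n\quad\mbox{if $k\neq k_j$.}$$
Also $|y_k|\leq1/n$.

We expand $\gamma,\eta,\chi$ on each ring in the Fourier modes $e^{\ii\xi X}/\sqrt N$ with $|\xi|\leq\pi$. The modes are orthogonal for $\boH$. On $\boW_j$, only non-zero multiples $\xi$ of $2\pi m/N$ occur. We fix such a mode, say with $\xi>0$, and write $\gamma_k,\eta_k,\chi_k$ for the coefficients at level $k$. We have
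\begin{equation}
\label{large}
n\geq3^\mu,\qquad n^2\xi\geq2\pi\,9^\mu.
\end{equation}

\subsection{Fourier sums}
Let $G(s)=\log|2\sinh(\pi s/N)|$. For $p=Re^{2\pi s/N}$ and $p'=Re^{2\pi s'/N}$,
\begin{equation}
\label{logG}
\log|p-p'|=G(s-s')+\log R+\frac\pi N\Re(s+s').
\end{equation}
From the series
$$G(y+\ii X)=\frac{\pi|y|}N-\sum_{q\geq1}\frac1qe^{-2\pi q|y|/N}\cos\frac{2\pi qX}N$$
we get, for $y\neq0$ and $\tau\in\{0,\frac12\}$,
\begin{equation}
\label{poisson}
\sum_{X\in(\Z+\tau)/N\Z}e^{\ii\xi X}G(y+\ii X)=-\pi\sum_{l\in\Z}e^{2\pi\ii l\tau}\,\frac{e^{-|\xi-2\pi l||y|}}{|\xi-2\pi l|}.
\end{equation}

Two adjacent rings correspond to $\tau=\frac12$. For $|y|\leq1$ the sum is then $-\pi/\xi+O(1)$, because the series alternates. Its derivative in $y$ is
$$D(\xi,y)=\pi\big(\tanh\pi y\cosh\xi y-\sinh\xi y\big).$$
This last formula also holds for $\xi=0$, where the sum is $\log(2\cosh\pi y)$. We have $D(0,y)=O(1)$, $D(\xi,y)-D(0,y)=O(\xi)$, and
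\begin{equation}
\label{D}
\partial_yD(\xi,y)=\frac{\pi^2}{\cosh^2\pi y}-\pi\xi+O(\xi^2y^2).
\end{equation}

For a single ring, take $\tau=0$ and $y=1$ in \eqref{poisson}. We have $G(1)=-\log N+O(1)$, and $G(1+\ii X)-G(\ii X)=O(X^{-2})$ for $0<|X|\leq N/2$. Hence
\begin{equation}
\label{ring}
\sum_{X\neq0}e^{\ii\xi X}G(\ii X)=-\frac\pi\xi+\log N+O(1).
\end{equation}
Finally, $\partial_yG(\ii X)=0$ and
\begin{equation}
\label{ring2}
\sum_{X\neq0}(1-\cos\xi X)\,\partial_y^2G(\ii X)=\sum_{l\in\Z\setminus\{0\}}\frac{1-\cos\xi l}{l^2}=\pi\xi-\frac{\xi^2}2.
\end{equation}

\subsection{Variation of the positions}
Norms are $\ell^2$ norms over the levels. Define
$$E(\eta)^2=\sum c_kc_{k+1}|\Delta\eta_k|^2+\xi^2\sum c_k^2|\eta_k|^2,$$
where $\Delta\eta_k$ is only taken between two levels of the tower.

Hardy's inequality states that $\sum_{d\geq1}|u_d|^2\leq4\sum_{d\geq1}d^2|\Delta u_d|^2$ for finitely supported $u$. Apply it from each end of the tower, to $\eta$ multiplied by a cut-off function at scale $n$. Since $c_k\asymp\iota n$ away from the ends, we obtain
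\begin{equation}
\label{hardy}
\iota\|\eta\|\leq C\Big(1+\frac1{n\xi}\Big)E(\eta).
\end{equation}
Next write $|\eta_{k_j}|^2\leq|\eta_k|^2+\sum_l\big|\Delta|\eta_l|^2\big|$, with $l$ between $k_j$ and $k$, and average over $|k-k_j|\leq n/10$. This gives
\begin{equation}
\label{peak}
c_{k_j}^2|\eta_{k_j}|^2\leq C\Big(\frac1{n\xi^2}+\frac1\xi\Big)E(\eta)^2.
\end{equation}

In the variables $\eta,\chi$, the only non-linear terms of $\boE_j$ are those involving the harmonic function $G$. So $\boH(\eta,\eta)=-Q(\eta)$ and $\boH(\chi,\chi)=Q(\chi)$ for the same quadratic form $Q$. By \eqref{ring2},
\begin{align*}
Q(\eta)=\sum c_kc_{k+1}\Big[&\partial_yD(0,y_k)\big(|\eta_k|^2+|\eta_{k+1}|^2\big)-2\partial_yD(\xi,y_k)\Re(\eta_k\overline{\eta_{k+1}})\Big]\\
&-(2\pi\xi-\xi^2)\sum c_k^2|\eta_k|^2.
\end{align*}
Using \eqref{D}, this becomes
\begin{align*}
Q(\eta)={}&\sum\big(\pi(\pi-\xi)+O(n^{-2})\big)c_kc_{k+1}|\Delta\eta_k|^2\\
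&+\xi^2\sum(1+O(n^{-2}))c_k^2|\eta_k|^2+\pi\xi\sum c_k\,\Delta^2c_k\,|\eta_k|^2.
\end{align*}
The first two sums together are at least $E(\eta)^2/C$. This is clear for $\xi\leq\pi/2$. For $\xi\geq\pi/2$, it holds because $E(\eta)^2\leq C\xi^2\sum c_k^2|\eta_k|^2$.

In the last term, the levels $k\neq k_j$ contribute at most $C\xi n^{-1}\iota\|\eta\|\,\|c\eta\|$, and the peak contributes at most $C\xi n^{-1}c_{k_j}^2|\eta_{k_j}|^2$. By \eqref{hardy} and \eqref{peak}, both are bounded by
$$C\Big(\frac1n+\frac1{n^2\xi}\Big)E(\eta)^2.$$
By \eqref{large}, for $\mu$ large we conclude that
\begin{equation}
\label{Q}
Q(\eta)\geq E(\eta)^2/C.
\end{equation}

\subsection{Variation of the sizes}
Extend $\gamma_k$ by zero outside the tower, and let
$$\Gamma^2=\xi^{-1}\|\Delta\gamma\|^2+(\log R)\|\gamma\|^2.$$
Recall that $\gamma$ has zero sum on each ring. By \eqref{logG}, \eqref{poisson} and \eqref{ring},
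\begin{equation}
\label{gamma}
-\boH(\gamma,\gamma)=\frac\pi\xi\|\Delta\gamma\|^2+\sum\Big(2\log\frac R{Nc_k}+O(1)\Big)|\gamma_k|^2\geq\Gamma^2.
\end{equation}

To compute $\boH(\gamma,\eta)$, we differentiate $\partial\boE_j/\partial\gamma_i$ in the direction $\eta$, using \eqref{logG}. The coefficient of the result at level $k$ is
\begin{align*}
-\pi\,\Delta^2b_k\,\eta_k-\frac{4\pi c_k}N\eta_k
&+c_{k+1}\big(D(0,y_k)\eta_k-D(\xi,y_k)\eta_{k+1}\big)\\
&-c_{k-1}\big(D(0,y_{k-1})\eta_k-D(\xi,y_{k-1})\eta_{k-1}\big),
\end{align*}
where $b_k=c_k+2\varphi^{j-1}_k/N$. Since $1/N\leq\xi$, all terms but the first have norm $O(E(\eta))$.

For the first term, we sum by parts and use $|\Delta b_k|\leq C\iota$:
$$\Big|\sum\Delta^2b_k\,\overline{\gamma_k}\eta_k\Big|\leq C\iota\big(\|\Delta\gamma\|\,\|\eta\|+\|\gamma\|\,\|\Delta\eta\|\big).$$
We have $\iota\|\Delta\eta\|\leq CE(\eta)$, $\|\Delta\gamma\|\leq2\|\gamma\|$ and $\|\Delta\gamma\|\leq\sqrt\xi\,\Gamma$. Together with \eqref{hardy}, this gives
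\begin{equation}
\label{cross}
|\boH(\gamma,\eta)|\leq C\Big(\frac1{\sqrt{\log R}}+\frac1{\sqrt{n^2\xi}}\Big)\Gamma\,E(\eta).
\end{equation}
The factor in parentheses is small when $\mu$ and $L$ are large.

\subsection{Conclusion}
For $w=(\gamma,\eta,\chi)\in\boW_j$, let $w'=(-\gamma,-\eta,\chi)\in\boW_j$. Since $\boH$ is symmetric, the terms which couple $\chi$ with $(\gamma,\eta)$ cancel in $\boH(w,w')$. By \eqref{Q}, \eqref{gamma} and \eqref{cross}, in each mode
\begin{align*}
\boH(w,w')&=-\boH(\gamma,\gamma)-2\boH(\gamma,\eta)+Q(\eta)+Q(\chi)\\
&\geq\frac1C\big(\Gamma^2+E(\eta)^2+E(\chi)^2\big).
\end{align*}
Summing over the modes, $\|w\|^2\leq\wO(1)\,\boH(w,w')$. Hence $\|w\|\leq\wO(1)\|\boH w\|$. The dimension of $\boW_j$ is $\wO(1)$, so the same estimate holds for the supremum norm. Proposition \ref{hessian} follows.
\cqfd

\begin{thebibliography}{99}
\bibitem{AM} S. Aryan, A. D. McWeeney: On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions. arXiv:2602.16048.
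\bibitem{CM} T. H. Colding, W. P. Minicozzi II: The Calabi--Yau conjectures for embedded surfaces. Ann. of Math. 167 (2008).
\bibitem{HM} D. Hoffman, W. H. Meeks III: The strong halfspace theorem for minimal surfaces. Invent. Math. 101 (1990).
\bibitem{JX} L. Jorge, F. Xavier: A complete minimal surface in $\R^3$ between two parallel planes. Ann. of Math. 112 (1980).
\bibitem{kapouleas} N. Kapouleas: Complete embedded minimal surfaces of finite total curvature. J. Differential Geom. 47 (1997).
\bibitem{karcher} H. Karcher: Embedded minimal surfaces derived from Scherk's examples. Manuscripta Math. 62 (1988).
\bibitem{KS} R. Kusner, N. Schmitt: The spinor representation of minimal surfaces. Preprint (1995).
\bibitem{MPR1} W. H. Meeks III, J. P\'erez, A. Ros: The geometry of minimal surfaces of finite genus I; curvature estimates and quasiperiodicity. J. Differential Geom. 66 (2004).
\bibitem{MPR2} W. H. Meeks III, J. P\'erez, A. Ros: The embedded Calabi--Yau conjecture for finite genus. Duke Math. J. 170 (2021).
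\bibitem{MR} W. H. Meeks III, H. Rosenberg: The uniqueness of the helicoid. Ann. of Math. 161 (2005).
\bibitem{RT} M. M. Rodr\'{\i}guez, G. Tinaglia: Nonproper complete minimal surfaces embedded in ${\mathbb H}^2\times\R$. Int. Math. Res. Not. (2015).
\bibitem{rosenberg} H. Rosenberg: Intersection of minimal surfaces of bounded curvature. Bull. Sci. Math. 125 (2001).
\bibitem{nosym} M. Traizet: An embedded minimal surface with no symmetries. J. Differential Geom. 60 (2002).
\bibitem{unbounded} M. Traizet: A minimal surface with unbounded curvature. Preprint (2010).
\bibitem{crelle} M. Traizet: Opening infinitely many nodes. J. Reine Angew. Math. 684 (2013).
\bibitem{horo} M. Traizet: Opening nodes on horosphere packings. arXiv:1403.7956.
\end{thebibliography}
\end{document}
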